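\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bGamma}{\mathbf{\Gamma}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Pol}{\op{Pol}}
\newcommand{\Tr}{\op{Tr}}
\newcommand{\Aut}{\op{Aut}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{On amenable quantum groups coming from trees}
\author{Claude}
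\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct amenable, non-unimodular discrete quantum groups that do not arise from $q$-deformations. They are attached to totally disconnected groups with a suitable Iwasawa decomposition, such as $SL_2(\F_q((t)))$ or the automorphism group of a regular tree of degree $n^2+1$, and they give a new source of non-tracial quantum Cayley graphs. All connected subquotients of their compact duals are of Kac type. We use them to show that Kaplansky's finiteness theorem fails for quantum groups, and to construct minimal actions of non-Kac compact quantum groups on injective factors.
\end{abstract}
\maketitle

\section{Introduction}
Quantum Cayley graphs were introduced in \cite{Was24} in order to bring geometry into the study of discrete quantum groups and to supply natural examples of infinite, non-tracial quantum graphs. The weight on such a graph is a Haar weight, so the graph is non-tracial exactly when the quantum group is not unimodular, that is, when its compact dual is not of Kac type. This never happens for an ordinary discrete group, and it is a basic problem to understand how it can happen at all.

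The examples in \cite{Was24} represent the two standard mechanisms. The first is $q$-deformation, starting with $SU_q(2)$ \cite{Wor87}. The dual of a $q$-deformed compact Lie group is amenable, and it quantizes the factor $AN$ in the Iwasawa decomposition of the complexified group. The second is liberation \cite{VDW96, Wan98}, whose output is non-amenable apart from a few small cases. Further examples have been built by twisting and by various products, see for instance \cite{NY16, KS24}. As far as we know, every amenable non-unimodular example in the literature has a $q$-deformation as a subquotient of its dual. For quantum groups with the fusion rules and dimensions of $SU(n)$, the classification in \cite{NY16} shows that twisted $q$-deformations are the only non-Kac possibility. One may therefore suspect that, in the amenable world, non-unimodularity always comes from a $q$-deformation.

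In this work we show that there is another source, which is non-archimedean. To a totally disconnected group $G$ with a compact open subgroup $K$ one associates a rigid $C^*$-tensor category $\cC(G,K)$ \cite{AV16}. A lattice acting simply transitively on $G/K$ gives a fiber functor on this category, and hence a unimodular quantum group. We replace the lattice by a non-discrete group $P$, a completed lamplighter group with base group $\Lambda$ (Definition \ref{Def:Iwasawa}). The model case is the group $\F_{n^2}((t))\rtimes\Z$ of affine maps, with $\Lambda=\Z$.

\begin{introtheorem}\label{Thm:A}
Let $G=PK$ be a lamplighter Iwasawa decomposition with base group $\Lambda$. Then there is a discrete quantum group $\bGamma$ whose compact dual $\G$ has representation category $\cC(G,K)$, and which is amenable if and only if $\Lambda$ is amenable. If $G$ is unimodular, then $\bGamma$ is unimodular if and only if $P$ is unimodular.
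\end{introtheorem}

This gives an amenable non-unimodular quantum group for $G=SL_2(\F_q((t)))$ and every prime power $q$. For the full automorphism group of a tree we can say exactly when an amenable quantum group exists.

\begin{introtheorem}\label{Thm:B}
Let $T$ be the regular tree of degree $q+1\geqslant3$ and let $K\subset\Aut(T)$ be a vertex stabilizer. Then $\cC(\Aut(T),K)$ is the representation category of the dual of an amenable discrete quantum group if and only if $q$ is a square. For $q=n^2$ there is such a dual $\G_n$ generated by an irreducible self-conjugate representation of dimension $2n$, whose modular matrix has the eigenvalues $n$ and $n^{-1}$, each with multiplicity $n$.
\end{introtheorem}

The smallest of these is a quantum group of $4\times4$ matrices of quantum dimension $5$. The next result shows that these quantum groups cannot be assembled from $q$-deformations or from their twists. Recall that a compact quantum group is \emph{connected} if it has no non-trivial finite quotient.

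\begin{introtheorem}\label{Thm:C}
In the situation of Theorem \ref{Thm:A}, let $G$ be unimodular. Then every connected subquotient of $\G$ is of Kac type. In particular no $q$-deformation of a non-trivial compact connected semisimple Lie group, with $0<q<1$, is a subquotient of $\G$.
\end{introtheorem}

The new quantum groups also behave differently from the old ones. Kaplansky proved that $xy=1$ implies $yx=1$ for square matrices over a complex group algebra \cite{Kap69}. His trace argument works for all unimodular discrete quantum groups, and the conclusion holds for $q$-deformations because their Hopf algebras are Noetherian. This property forces the antipode of a Hopf algebra to be injective \cite{Skr06}, so it fails for some Hopf algebras with pathological antipodes. We are not aware of an earlier counterexample among compact quantum groups.

\begin{introtheorem}\label{Thm:D}
There is $y\in M_n(\Pol(\G_n))$ with $y^*y=1$ and $yy^*\neq1$. Consequently there is a finitely generated amenable discrete quantum group whose group algebra is not directly finite.
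\end{introtheorem}

Our last result concerns actions. Coamenable compact quantum groups of Kac type act minimally on the hyperfinite $\mathrm{II}_1$ factor \cite{Vae05}. Outside the Kac case the product type actions are no longer minimal \cite{Izu02}, and the minimal actions constructed in \cite{Ued99} live on non-injective factors. For $SU_q(2)$ the existence of a minimal action on an injective factor is tied to the existence of hyperfinite subfactors with Temperley--Lieb standard invariant, which is known for special values of the index \cite{Bis94, BC25}. For our quantum groups there is no such difficulty.

\begin{introtheorem}\label{Thm:E}
For every $n\geqslant2$ the non-Kac compact quantum group $\G_n$ admits a minimal action on an injective factor.
\end{introtheorem}

The construction combines several known ingredients. Fiber functors correspond to ergodic actions of full multiplicity \cite{Wass88, BDRV06}, and we use the standard such action of a product of finite abelian groups on a UHF algebra. The trace-scaling shift on the stabilized UHF algebra goes back to \cite{Cun77}, and the groups $P$ are the semirestricted wreath products of \cite{Cor19}. The idea that an infinite product of cocycles can change the nature of a quantum group appears in \cite{DC10}. The new point is that the action of the compact open subgroup extends to all of $P$ after stabilization, and that the resulting dimensions are exactly the square roots of the modular function needed for amenability.

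The paper is organized as follows. In section \ref{Sec:Prelim} we recall what we need about quantum groups and about the categories $\cC(G,K)$. The fiber functor is constructed in section \ref{Sec:Fiber}. In section \ref{Sec:Amen} we decide when the quantum group is amenable, and then turn to trees and the corresponding quantum Cayley graphs. The last section \ref{Sec:Algebra} contains the proofs of Theorems \ref{Thm:C}, \ref{Thm:D} and \ref{Thm:E}, followed by some open questions.

\section{Preliminaries}\label{Sec:Prelim}
We follow the conventions of \cite{NT13}. For a compact quantum group $\G$ we denote by $\Pol(\G)$ its Hopf $*$-algebra, by $\varepsilon$, $S$ and $h$ the counit, the antipode and the Haar state, and by $\bGamma$ the discrete dual. Thus $\Pol(\G)$ is the group algebra of $\bGamma$. Representations $U\in\op{B}(H_U)\otimes\Pol(\G)$ are finite dimensional and unitary, and the tensor product of $U$ and $V$ is $U_{13}V_{23}$.

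Every representation has a positive invertible \emph{modular matrix} $\rho_U$. In an orthonormal eigenbasis of $\rho_U$, with eigenvalues $\rho_i$, we have
\begin{equation}\label{Eq:modular}
S^2(u_{ij})=\rho_i\rho_j^{-1}u_{ij},\qquad h(u_{ij}u_{ij}^*)=\rho_i\rho_j\,h(u_{ij}^*u_{ij}).
\end{equation}
The quantum group $\bGamma$ is unimodular iff $\rho_U=1$ for all $U$, iff $S^2=\op{Id}$. If $(R,\overline R)$ is a standard solution of the conjugate equations for $U$, and $\overline R$ is viewed as a vector in $H_U\otimes H_{\overline U}$, then
\begin{equation}\label{Eq:rho}
\langle\overline R,(X\otimes1)\overline R\rangle=\Tr(\rho_UX),\qquad X\in\op{B}(H_U).
\end{equation}
We will use two standard theorems.

\begin{thm}[{\cite{Wor88}, \cite[Section 2.3]{NT13}}]\label{Thm:TK}
Let $\cC$ be a rigid $C^*$-tensor category with simple unit and let $F$ be a unitary fiber functor on $\cC$. Then there is a compact quantum group $\G$ and a unitary monoidal equivalence $E\mapsto U^E$ from $\cC$ to $\op{Rep}\G$ under which $F$ becomes the forgetful functor.
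\end{thm}

\begin{thm}[{\cite{Ban99, Tom06}, \cite[Section 2.7]{NT13}}]\label{Thm:Kesten}
The quantum group $\bGamma$ is amenable if and only if $\|\chi_U\|=\dim H_U$ for every self-conjugate representation $U$ of $\G$, where the norm of the character $\chi_U$ is taken in the reduced $C^*$-algebra.
\end{thm}

The Haar state is faithful on the reduced $C^*$-algebra, so for a self-conjugate $U$ we have
\begin{equation}\label{Eq:moments}
\|\chi_U\|=\lim_{k\to\infty}h(\chi_U^{2k})^{1/2k}=\lim_{k\to\infty}\left(\dim\op{End}(U^{\otimes k})\right)^{1/2k}.
\end{equation}

Let now $G$ be a second countable, totally disconnected, locally compact group and let $K\subset G$ be a compact open subgroup. Put $V:=G/K$ and let $o\in V$ be the base point. The following category was studied in \cite{AV16}, see also \cite{RV24}.

\begin{defn}
A \emph{bundle} is a family $E=(E_{xy})_{x,y\in V}$ of finite dimensional Hilbert spaces with a continuous action of $G$ by unitaries $g\colon E_{xy}\to E_{gx,gy}$, such that $E_{oy}=0$ for all but finitely many $y$. Morphisms are equivariant families of linear maps. The resulting category is denoted by $\cC(G,K)$. Its tensor product and conjugation are given by
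\[
(E\otimes E')_{xz}:=\bigoplus_yE_{xy}\otimes E'_{yz},\qquad\overline E_{xy}:=\overline{E_{yx}}.
\]
\end{defn}

The unit is the trivial line bundle on the diagonal, and it is simple. A bundle is determined by the $K$-equivariant family $(E_{oy})_y$. Hence a simple bundle is supported on the orbit of one pair $(o,y)$ and is given by an irreducible representation of the stabilizer of this pair. The bundles supported on the diagonal form a copy of $\op{Rep}K$.

Choose orthonormal bases $(v_i^{xy})_i$ of the spaces $E_{xy}$. The vectors
\begin{equation}\label{Eq:conj}
R_x:=\sum_{y,i}\overline{v_i^{yx}}\otimes v_i^{yx}\in(\overline E\otimes E)_{xx},\qquad\overline R_x:=\sum_{y,i}v_i^{xy}\otimes\overline{v_i^{xy}}\in(E\otimes\overline E)_{xx}
\end{equation}
define a solution of the conjugate equations, so the category is rigid.

\begin{lem}\label{Lem:standard}
If $G$ is unimodular, then the solution \eqref{Eq:conj} is standard.
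\end{lem}
\begin{proof}
By \cite[Theorem 2.2.16]{NT13} we have to check that the two traces on $\op{End}(E)$ defined by this solution agree. They are $X\mapsto\sum_y\Tr(X_{oy})$ and $X\mapsto\sum_y\Tr(X_{yo})$. The $G$-orbit of $(o,go)$ contributes $[K:K\cap gKg^{-1}]$ equal terms to the first sum, and $[gKg^{-1}:K\cap gKg^{-1}]$ copies of the same term to the second one. By unimodularity the two indices are equal.
\end{proof}

\section{Fiber functors from lamplighter groups}\label{Sec:Fiber}
\subsection{Lamplighter Iwasawa decompositions}
Fix a finite abelian group $B$ of order $n\geqslant2$ and put $A:=B\times\widehat B$. Let a countable group $\Lambda$ act on a countable set $I$, and let $J\subset I$ be a subset such that $\lambda J\triangle J$ is finite for every $\lambda\in\Lambda$. The formula
\[
\kappa(\lambda):=|\lambda J\setminus J|-|J\setminus\lambda J|
\]
defines a homomorphism $\kappa\colon\Lambda\to\Z$. For $J'\subset I$ we write $A^{J'}$ for the group of functions $I\to A$ supported in $J'$. We define
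\[
P:=\{f\colon I\to A\ :\ \op{supp}(f)\setminus J\text{ is finite}\}\rtimes\Lambda,
\]
and we topologize $P$ so that the profinite group $O:=A^J$ is open. Elements of $P$ will be written as $f\lambda$. The conjugate of $O$ by $f\lambda$ is $A^{\lambda J}$, whose Haar measure is $n^{2\kappa(\lambda)}$ times that of $O$. So $P$ is unimodular iff $\kappa=0$.

\begin{defn}\label{Def:Iwasawa}
A \textbf{lamplighter Iwasawa decomposition} of $(G,K)$ with base group $\Lambda$ is an embedding of a group $P$ as above as a closed subgroup of $G$, such that $G=PK$ and $P\cap K=O$.
\end{defn}

We fix such a decomposition. Then $V=P/O$, and forgetting a part of the symmetry gives a unitary tensor functor $\cC(G,K)\to\cC(P,O)$. For a point $x=f\lambda o\in V$ we put
\[
\pi(x):=\lambda,\qquad J_x:=\lambda J,\qquad\kappa(x):=\kappa(\lambda).
\]
The stabilizer of $x$ in $P$ is $A^{J_x}$.

\subsection{The fiber functor}
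For $a=(b,\chi)\in A$ let $W_a\in M_n=\op{B}(\ell^2(B))$ be the product of the translation by $b$ and the multiplication by $\chi$. Then $a\mapsto\op{Ad}W_a$ is an action of $A$ on $M_n$. The $n^2$ operators $W_{a'}$ are eigenvectors for this action, with pairwise distinct characters. Hence every character of $A$ occurs in $M_n$ exactly once.

Fix a rank one projection $r\in M_n$. Let $\cX$ be the restricted algebraic tensor product of copies of $M_n$ indexed by $I$, spanned by the tensors $\bigotimes_ix_i$ with $x_i=1$ for almost all $i\in J$ and $x_i=r$ for almost all $i\notin J$. This is a $*$-algebra and an increasing union of matrix algebras. We let $f$ act on $\cX$ by $\bigotimes_i\op{Ad}W_{f(i)}$, and we let $\lambda$ permute the factors. The first action is well defined because $f$ has finite support outside $J$, and the second one because $\lambda J\triangle J$ is finite. Together they give an action $\alpha$ of $P$ on $\cX$.

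The projection $p_o:=\bigotimes_{i\in J}1\otimes\bigotimes_{i\notin J}r$ is invariant under $O$, so we can define $p_{go}:=\alpha_g(p_o)$ for $g\in P$. The projection $p_x$ is an elementary tensor, with entries equal to $1$ on $J_x$ and of rank one outside $J_x$.

\begin{lem}\label{Lem:multiplicity}
The stabilizer of $(x,y)$ in $P$ is $A^{J_x\cap J_y}$. Each of its continuous characters occurs in $p_x\cX p_y$ with multiplicity $n^{|J_x\triangle J_y|}$. In particular the elements of $p_x\cX p_x$ fixed by $A^{J_x}$ are the multiples of $p_x$.
\end{lem}
\begin{proof}
The space $p_x\cX p_y$ is a restricted tensor product over $i\in I$. The factor at $i$ is $M_n$ for $i\in J_x\cap J_y$, it has dimension $n$ for $i\in J_x\triangle J_y$, and it is one-dimensional for all other $i$. The stabilizer acts only on the factors of the first kind. In their product every continuous character occurs exactly once.
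\end{proof}

For $E\in\cC(P,O)$ let $F(E)$ be the space of families $\xi=(\xi_{xy})_{x,y\in V}$ with
\[
\xi_{xy}\in E_{xy}\otimes p_x\cX p_y,\qquad\xi_{gx,gy}=(g\otimes\alpha_g)\xi_{xy}\quad\text{for }g\in P.
\]
Morphisms of bundles act on the first leg. We will use the $\cX$-valued form given by $(v\otimes a\,|\,w\otimes b):=\langle v,w\rangle\,ba^*$. For $\xi,\eta\in F(E)$ the element $\sum_y(\xi_{xy}|\eta_{xy})$ of $p_x\cX p_x$ is fixed by the stabilizer of $x$. By Lemma \ref{Lem:multiplicity} and transitivity there is a scalar $\langle\xi,\eta\rangle$ such that
\begin{equation}\label{Eq:inner}
\sum_y(\xi_{xy}|\eta_{xy})=\langle\xi,\eta\rangle\,p_x\qquad\text{for all }x\in V.
\end{equation}
This is an inner product, because $\cX$ is a union of matrix algebras, and $F$ is a $*$-functor for it. Finally, for $\xi\in F(E)$ and $\eta\in F(E')$ we define $\xi\eta\in F(E\otimes E')$ by
\[
(\xi\eta)_{xz}:=\bigoplus_y\xi_{xy}\eta_{yz},\qquad\text{where }(v\otimes a)(w\otimes b):=(v\otimes w)\otimes ab.
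\]

\begin{thm}\label{Thm:fiber}
The functor $F$, with the maps $\xi\otimes\eta\mapsto\xi\eta$, is a unitary fiber functor on $\cC(P,O)$. For every $x\in V$ we have
\begin{equation}\label{Eq:dim}
\dim F(E)=\sum_yn^{\kappa(y)-\kappa(x)}\dim E_{xy}.
\end{equation}
\end{thm}
\begin{proof}
The right-hand side of \eqref{Eq:dim} does not depend on $x$, so we take $x=o$. An element of $F(E)$ amounts to a choice, for one point $y$ in each $O$-orbit, of an $A^{J\cap J_y}$-invariant vector in $E_{oy}\otimes p_o\cX p_y$. The representation $E_{oy}$ is a sum of characters, so by Lemma \ref{Lem:multiplicity} these vectors form a space of dimension $n^{|J\triangle J_y|}\dim E_{oy}$. The orbit of $y$ has $[A^J:A^{J\cap J_y}]=n^{2|J\setminus J_y|}$ points. Since
\[
|J\triangle J_y|-2|J\setminus J_y|=\kappa(y),
\]
we obtain \eqref{Eq:dim}.

The product $\xi\eta$ is natural and associative. The image of the unit object is spanned by the unit vector $(p_x)_x$, which is a unit for this product. The maps $\xi\otimes\eta\mapsto\xi\eta$ are isometric: summing first over $z$ and using \eqref{Eq:inner} at the point $y$, we get
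\[
\sum_{y,z}(\xi_{xy}\eta_{yz}\,|\,\xi'_{xy}\eta'_{yz})=\langle\eta,\eta'\rangle\sum_y(\xi_{xy}|\xi'_{xy})=\langle\eta,\eta'\rangle\langle\xi,\xi'\rangle\,p_x.
\]
By \eqref{Eq:dim} we have $\dim F(E\otimes E')=\dim F(E)\dim F(E')$, so these isometries are unitary. Finally $F(E)\neq0$ whenever $E\neq0$, so $F$ is faithful.
\end{proof}

Composing $F$ with $\cC(G,K)\to\cC(P,O)$ gives a unitary fiber functor on $\cC(G,K)$, which we also denote by $F$. From now on $\G$ is the compact quantum group provided by Theorem \ref{Thm:TK}, and $\bGamma$ is its dual.

\subsection{Modular matrices}
For a bundle $E$ and $k\in\Z$ let $E^{(k)}$ be the part of $E$ supported on the pairs $(x,y)$ with $\kappa(y)-\kappa(x)=k$. These parts are $P$-equivariant, though usually not $G$-equivariant, and we have an orthogonal decomposition $F(E)=\bigoplus_kF(E^{(k)})$.

\begin{prop}\label{Prop:modular}
Suppose that $G$ is unimodular and let $E\in\cC(G,K)$. Then the modular matrix of $U^E$ acts on $F(E^{(k)})$ as the scalar $n^{-k}$. In particular $\bGamma$ is unimodular if and only if $P$ is.
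\end{prop}
\begin{proof}
In $\cC(P,O)$ the solution \eqref{Eq:conj} for $E$ is the direct sum of the analogous solutions $(R_k,\overline R_k)$ for the bundles $E^{(k)}$. Let $m:=\dim F(E^{(k)})$ and assume that $m>0$. The images of $R_k$ and $\overline R_k$ under $F$ solve the conjugate equations for the Hilbert space $F(E^{(k)})$. Hence the conjugate of $E^{(k)}$ is also sent to a space of dimension $m$. Moreover the operator $\varrho_k$ on $F(E^{(k)})$ defined from $F(\overline R_k)$ as in \eqref{Eq:rho} is positive and invertible, with $\Tr\varrho_k=\|\overline R_k\|^2$ and $\Tr\varrho_k^{-1}=\|R_k\|^2$.

We now apply \eqref{Eq:dim} to $E^{(k)}$ and to its conjugate, which is concentrated in degree $-k$. This gives
\[
\Tr\varrho_k=\sum_y\dim E^{(k)}_{oy}=n^{-k}m,\qquad\Tr\varrho_k^{-1}=\sum_y\dim E^{(k)}_{yo}=n^km.
\]
So there is equality in the Cauchy--Schwarz inequality $m^2\leqslant\Tr\varrho_k\Tr\varrho_k^{-1}$, and therefore $\varrho_k=n^{-k}$. By Lemma \ref{Lem:standard} and \eqref{Eq:rho} the modular matrix is $\bigoplus_k\varrho_k$.

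Every pair $(o,y)$ lies in the support of some bundle. Hence all modular matrices are trivial iff $\kappa=0$.
\end{proof}

\section{Amenability and quantum Cayley graphs}\label{Sec:Amen}
\subsection{Norms of characters}
For a self-conjugate bundle $E$ we define the matrix $a_E:=(\dim E_{xy})_{x,y\in V}$. It is symmetric, $G$-invariant and has finite row sums, so it is a bounded self-adjoint operator on $\ell^2(V)$. By transitivity all the vectors $\delta_x$ have the same spectral measure, hence
\begin{equation}\label{Eq:radius}
\|a_E\|=\lim_{k\to\infty}\|a_E^k\delta_o\|^{1/k}.
\end{equation}
The next lemma does not use the Iwasawa decomposition.

\begin{lem}\label{Lem:norm}
Let $E\in\cC(G,K)$ be self-conjugate. For every unitary fiber functor on $\cC(G,K)$, the character $\chi$ of the representation corresponding to $E$ satisfies $\|\chi\|=\|a_E\|$.
\end{lem}
\begin{proof}
Write $a:=a_E$. The algebra $\op{End}(E^{\otimes k})$ consists of the $K$-equivariant endomorphisms of the family $((E^{\otimes k})_{oy})_y$. Its dimension is therefore at most $\sum_y((a^k)_{oy})^2=\|a^k\delta_o\|^2$, and \eqref{Eq:moments} gives $\|\chi\|\leqslant\|a\|$.

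For the other inequality fix $m\geqslant1$. Let $\Omega$ be the finite $K$-invariant set of those $y$ for which $(a^j)_{oy}\neq0$ for some $0\leqslant j\leqslant m$, and let $a_\Omega$ be the compression of $a$ to $\ell^2(\Omega)$. The actions of $K$ on $\Omega$ and on $\bigoplus_{x,y\in\Omega}E_{xy}$ factor through a finite group $Q$. The space $(E^{\otimes k})_{oy}$ is a direct sum indexed by paths from $o$ to $y$. Let $L_y$ be the part corresponding to the paths that stay in $\Omega$. Then $(L_y)_y$ is a $Q$-equivariant family with $\dim L_y=(a_\Omega^k)_{oy}$. Counting its equivariant endomorphisms by characters and keeping only the term $g=1$, we get
\[
\dim\op{End}(E^{\otimes k})\geqslant\frac1{|Q|}\sum_{g\in Q}\ \sum_{y:\,gy=y}|\Tr(g|_{L_y})|^2\geqslant\frac{\|a_\Omega^k\delta_o\|^2}{|Q|}.
\]
By Jensen's inequality $\|a_\Omega^{jm}\delta_o\|\geqslant\|a_\Omega^m\delta_o\|^j=\|a^m\delta_o\|^j$. Since $Q$ does not depend on $k$, it follows from \eqref{Eq:moments} that $\|\chi\|\geqslant\|a^m\delta_o\|^{1/m}$. We conclude by \eqref{Eq:radius}.
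\end{proof}

\subsection{Amenability}
It remains to compare $\|a_E\|$ with $\dim F(E)$. The computation is of the kind familiar from random walks on transitive graphs \cite{SW90}.

\begin{thm}\label{Thm:amenable}
The quantum group $\bGamma$ is amenable if and only if $\Lambda$ is amenable.
\end{thm}
\begin{proof}
Suppose that $\Lambda$ is amenable. Let $E$ be a non-zero self-conjugate bundle and let $a:=a_E$. By Theorem \ref{Thm:Kesten} and Lemma \ref{Lem:norm} it suffices to show that $\|a\|\geqslant\dim F(E)$.

Choose a finite set $\Sigma\subset\Lambda$ and a set $J_0\supset J$ with $J_0\setminus J$ finite, such that every $y$ with $a_{oy}\neq0$ has the form $f'\lambda'o$ with $\lambda'\in\Sigma$ and $f'\in A^{J_0}$. For a non-empty finite set $D\subset\Lambda$ put
\[
J_1:=J\cup\bigcup_{\lambda\in D}\lambda J_0,\qquad\Phi:=\{f\lambda o:\lambda\in D,\ f\in A^{J_1}\},\qquad\zeta(x):=n^{\kappa(x)}1_\Phi(x).
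\]
The number of points of $\Phi$ lying over a given $\lambda\in D$ is
\[
[A^{J_1}:A^{\lambda J}]=n^{2|J_1\setminus J|-2\kappa(\lambda)}.
\]
Hence all $\lambda\in D$ contribute equally to $\|\zeta\|^2$.

Let $x=f\lambda o\in\Phi$, with $f\in A^{J_1}$ and $\lambda\Sigma\subset D$. Every $y$ with $a_{xy}\neq0$ has the form $f\lambda f'\lambda'o=f(\lambda f'\lambda^{-1})\lambda\lambda'o$ with $f',\lambda'$ as above. As $\lambda f'\lambda^{-1}\in A^{J_1}$, such a point $y$ belongs to $\Phi$. Formula \eqref{Eq:dim} now gives $(a\zeta)(x)=\dim F(E)\,\zeta(x)$. All entries of $a$ and $\zeta$ are non-negative, so
\[
\langle\zeta,a\zeta\rangle\geqslant\dim F(E)\,\frac{|\{\lambda\in D:\lambda\Sigma\subset D\}|}{|D|}\,\|\zeta\|^2.
\]
Letting $D$ run through a F{\o}lner sequence, we get $\|a\|\geqslant\dim F(E)$.

Suppose now that $\Lambda$ is not amenable. Choose a finite set $\Sigma\ni1$ that generates a non-amenable subgroup, and a self-conjugate bundle $E$ with $E_{o,\lambda o}\neq0$ for all $\lambda\in\Sigma$. Put $a:=a_E$ and $b_{xy}:=n^{\kappa(y)-\kappa(x)}a_{xy}$. The matrix $b$ is $P$-invariant, so its image under $\pi$ is the convolution by the measure
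\[
\mu(\lambda):=\sum_{\pi(y)=\lambda}b_{oy}.
\]
The total mass of $\mu$ is $\dim F(E)$, and its support contains $\Sigma$. We have $(a^k)_{oo}=(b^k)_{oo}\leqslant\mu^{*k}(1)$. By \eqref{Eq:radius} the norm $\|a\|$ is at most the norm of $\mu$ in $C_r^*(\Lambda)$, which is smaller than $\dim F(E)$ by Kesten's theorem \cite{Kes59}. So $\bGamma$ is not amenable.
\end{proof}

Theorem \ref{Thm:A} follows from Theorem \ref{Thm:fiber}, Proposition \ref{Prop:modular} and Theorem \ref{Thm:amenable}.

\subsection{Examples}
In the first two examples $\Lambda=\Z$ acts on $I=\Z$ by translations and $J=\{0,1,2,\dots\}$. Then $P=A((t))\rtimes\Z$, $O=A[[t]]$ and $\kappa(k)=-k$.

\begin{ex}
Let $q$ be a prime power, $G=SL_2(\F_q((t)))$ and $K=SL_2(\F_q[[t]])$. Take $B=\F_q$ and identify $A$ with $\F_q+\F_qt$, so that $\F_q((t))=A((t^2))$. The matrices
\[
\begin{pmatrix}t^k&f\\0&t^{-k}\end{pmatrix},\qquad k\in\Z,\quad f\in\F_q((t)),
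\]
form a copy of $P$ with $P\cap K=O$. The usual Iwasawa decomposition gives $G=PK$. Since $G$ is unimodular, we obtain an amenable non-unimodular quantum group.
\end{ex}

\begin{ex}\label{Ex:tree}
Let $n\geqslant2$ and $B=\Z/n\Z$. The \emph{parent} of a point $x=fko$ of $P/O$ is the point $x^+:=f(k-1)o$. We have $\kappa(x^+)=\kappa(x)+1$, and every point has $n^2$ children. Joining each point to its parent we get the regular tree $T$ of degree $n^2+1$. The group $P$ is a closed vertex-transitive subgroup of the unimodular group $G=\Aut(T)$, so we have a lamplighter Iwasawa decomposition. We denote the resulting quantum groups by $\G_n$ and $\bGamma_n$.
\end{ex}

For a regular tree let $E_r$ be the trivial line bundle on the pairs of vertices at distance $r$. It is self-conjugate, and it is simple because $\Aut(T)$ acts transitively on such pairs.

\begin{proof}[Proof of Theorem \ref{Thm:B}]
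The matrix $a_{E_1}$ is the adjacency matrix of the tree, whose norm is $2\sqrt q$ \cite{Kes59}. If the category comes from an amenable quantum group, then $2\sqrt q$ is the dimension of a Hilbert space, by Lemma \ref{Lem:norm} and Theorem \ref{Thm:Kesten}. So $q$ is a square.

Conversely, let $q=n^2$. The quantum group $\bGamma_n$ is amenable by Theorem \ref{Thm:amenable}. By \eqref{Eq:dim} we have $\dim F(E_1^{(1)})=1\cdot n$ and $\dim F(E_1^{(-1)})=n^2\cdot n^{-1}$, and Proposition \ref{Prop:modular} gives the modular matrix.

It remains to check that $E_1$ generates the category. A simple bundle is given by a vertex $y$ and an irreducible representation $\sigma$ of the stabilizer $K_y$ of $y$ in $K$. Choose a ball around $o$ that contains $y$ and whose pointwise stabilizer $K'$ lies in the kernel of $\sigma$. Take a path from $o$ to $y$ that stays in this ball and visits all its vertices, and let $m$ be its length. The $K_y$-orbit of this path spans a copy of the regular representation of $K_y/K'$ inside $(E_1^{\otimes m})_{oy}$. Hence our simple bundle is contained in $E_1^{\otimes m}$.
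\end{proof}

\begin{ex}\label{Ex:lattice}
If $I=\emptyset$, then $P=\Lambda$ is a lattice acting simply transitively on $V$, and we are in the situation of compact bicrossed products \cite{FMP17}. The free product of $n^2+1$ copies of $\Z/2\Z$ is such a lattice in $\Aut(T)$. By Theorem \ref{Thm:A} it gives a unimodular, non-amenable quantum group $\bGamma_n'$, whose dual is monoidally equivalent to $\G_n$.
\end{ex}

\subsection{The quantum Cayley graph}
The representation $U^{E_1}$ of $\G_n$ is irreducible, non-trivial, self-conjugate and generating. So its central support in $\ell^\infty(\bGamma_n)$ defines a quantum Cayley graph in the sense of \cite[Section 5]{Was24}. This graph is non-tracial and regular, and its degree is the squared quantum dimension $(n^2+1)^2$.

\begin{prop}
For $r\geqslant1$ the ball of radius $r$ in this graph contains an irreducible representation of dimension $2n^r+(r-1)(n^2-1)n^{r-2}$. Its modular matrix has the eigenvalues $n^r,n^{r-2},\dots,n^{-r}$.
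\end{prop}
\begin{proof}
Take $U^{E_r}$, which is contained in the $r$-th tensor power of $U^{E_1}$. A geodesic of length $r$ starting at $o$ makes $j$ steps to a parent and then $r-j$ steps to a child, and its endpoint $y$ has $\kappa(y)=2j-r$. There are $n^{2r}$ such geodesics for $j=0$, one for $j=r$, and $(n^2-1)n^{2(r-j-1)}$ for $0<j<r$. Now apply \eqref{Eq:dim} and Proposition \ref{Prop:modular}.
\end{proof}

These are the eigenvalues that occur for $SU_q(2)$ with $q=n^{-1}$, but here their multiplicities grow exponentially. So the amenability of $\bGamma_n$ is not explained by slow growth, whether one counts quantum dimensions as in \cite{Was24} or ordinary ones. Its Cayley graph even has the same ball volumes as that of the non-amenable $\bGamma_n'$, since these volumes depend only on the representation category.

\section{The group algebra}\label{Sec:Algebra}
In this section $G$ is unimodular. We start by showing that the modular matrices are produced by representations of $K$.

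For a bundle $E$ let $D$ be the bundle supported on the diagonal with $D_{xx}:=\ell^2(\{y:E_{xy}\neq0\})$. An element $b\in F(D)$ is a $P$-equivariant family of elements $b_x(y)\in p_x\cX p_x$. It acts on $F(E)$ by
\[
(\theta(b)\xi)_{xy}:=b_x(y)\,\xi_{xy}.
\]

\begin{lem}\label{Lem:covariance}
Let $b\in F(D)$ and write $U^D(b\otimes1)=\sum_jb_j\otimes z_j$. Then
\[
U^E(\theta(b)\otimes1)=\Big(\sum_j\theta(b_j)\otimes z_j\Big)U^E.
\]
\end{lem}
\begin{proof}
The maps $D_{xx}\otimes E_{xy}\ni\varphi\otimes v\mapsto\varphi(y)v$ form a morphism $D\otimes E\to E$ in $\cC(G,K)$. Its image under $F$ is the map $b\otimes\xi\mapsto\theta(b)\xi$, which therefore intertwines $U^D_{13}U^E_{23}$ with $U^E$.
\end{proof}

\subsection{Connected subquotients}
A closed subgroup of a compact quantum group is given by a quotient Hopf $*$-algebra, and a quotient group by a Hopf $*$-subalgebra. By a \emph{subquotient} we mean the result of finitely many such steps. Connectedness means that $\C1$ is the only finite dimensional Hopf $*$-subalgebra.

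A finite dimensional Hopf $*$-subalgebra $\cF$ is a $C^*$-algebra. We denote by $e_\cF$ the support projection of its counit, so that $e_\cF z=\varepsilon(z)e_\cF$ for $z\in\cF$. Every element of $\cF$ with this property is a multiple of $e_\cF$. We will consider the following property of a compact quantum group:
\begin{itemize}
\item[$(*)$] whenever $S^2(x)=cx$ with $c\neq1$, there is a finite dimensional Hopf $*$-subalgebra $\cF$ such that $e_\cF x=0$.
\end{itemize}

\begin{prop}\label{Prop:star}
The quantum group $\G$ has property $(*)$.
\end{prop}
\begin{proof}
Let $S^2(x)=cx$ with $c\neq1$. Choose $E$ such that $x$ is a linear combination of the coefficients $u_{ij}$ of $U^E$, written in an eigenbasis of the modular matrix $\rho$. By \eqref{Eq:modular} only coefficients with $\rho_i\neq\rho_j$ are needed.

The bundle $D$ is a representation of a finite quotient of $K$, so the coefficients of $U^D$ generate a finite dimensional Hopf $*$-subalgebra $\cF$. Define $b\in F(D)$ by $b_x(y):=n^{\kappa(x)-\kappa(y)}p_x$. By Proposition \ref{Prop:modular} we have $\theta(b)=\rho$. In the notation of Lemma \ref{Lem:covariance} we have $z_j\in\cF$ and $\sum_j\varepsilon(z_j)b_j=b$. Multiplying the identity of that lemma from the left by $1\otimes e_\cF$, we get
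\[
(1\otimes e_\cF)U^E(\rho\otimes1)=(\rho\otimes e_\cF)U^E.
\]
This says that $(\rho_i-\rho_j)e_\cF u_{ij}=0$ for all $i,j$. Hence $e_\cF x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:C}]
We first show that $(*)$ passes to subquotients. Let $\varphi$ be a surjective morphism of Hopf $*$-algebras of compact quantum groups. Since $S^2$ is diagonalizable, every eigenvector of $S^2$ in the image lifts to an eigenvector with the same eigenvalue. Moreover $\varphi(e_\cF)=e_{\varphi(\cF)}$. So $(*)$ passes to closed subgroups.

Next let $\cH$ be a Hopf $*$-subalgebra, and let $\mathbb E$ be the projection onto $\cH$ that kills the coefficients of all irreducible representations not belonging to $\cH$. This is the Haar state preserving conditional expectation, so it is $\cH$-bimodular. Suppose that $x\in\cH$ and $e_\cF x=0$. Then $\mathbb E(e_\cF)x=0$. The element $\mathbb E(e_\cF)$ belongs to the Hopf $*$-subalgebra $\cF\cap\cH$, and it is non-zero because $h(e_\cF)>0$. For $z\in\cF\cap\cH$ we have
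\[
\mathbb E(e_\cF)z=\mathbb E(e_\cF z)=\varepsilon(z)\mathbb E(e_\cF).
\]
So $\mathbb E(e_\cF)$ is a non-zero multiple of $e_{\cF\cap\cH}$, and $(*)$ passes to quotient groups.

By Proposition \ref{Prop:star} every subquotient of $\G$ has property $(*)$. In a connected one we always have $e_\cF=1$, so $(*)$ forces $S^2=\op{Id}$.

Finally, a $q$-deformation as in the statement is not of Kac type. It is connected because it has the fusion rules of a connected compact group.
\end{proof}

\subsection{A one-sided inverse}
We now specialize to $\G_n$ and $E=E_1$. Write $U:=U^{E_1}$ and $H_\pm:=F(E_1^{(\pm1)})$. Let $\pi_\pm$ be the projections onto $H_\pm$, which we identify with $\pi_\pm\otimes1$.

\begin{proof}[Proof of Theorem \ref{Thm:D}]
We will show that the corner
\[
w:=\pi_+U\pi_+\in\op{B}(H_+)\otimes\Pol(\G_n)\simeq M_n(\Pol(\G_n))
\]
is a partial isometry whose range projection is strictly smaller than its source projection.

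The parent $x^+$ is fixed by the stabilizer of $x$ in $P$. By Lemma \ref{Lem:multiplicity}, for every $b\in F(D)$ there is a scalar $\omega(b)$ with $b_x(x^+)=\omega(b)p_x$ for all $x$. Hence $\theta(b)$ commutes with $\pi_+$ and $\pi_+\theta(b)=\omega(b)\pi_+$. For the element $b_x(y):=\delta_{y,x^+}p_x$ we have $\theta(b)=\pi_+$. Lemma \ref{Lem:covariance} then shows that the projection $U\pi_+U^*$ commutes with $\pi_+$ and that
\[
\pi_+U\pi_+U^*=\pi_+\otimes e,\qquad\text{where }e:=\sum_j\omega(b_j)z_j.
\]
It follows that $e$ is a projection and that
\begin{equation}\label{Eq:corner}
ww^*=\pi_+\otimes e,\qquad(1\otimes e)\pi_+U\pi_-=0.
\end{equation}
In particular $w$ is a partial isometry.

Next we use self-conjugacy. The morphism $\overline R$ from \eqref{Eq:conj} gives an invariant vector of $U_{13}U_{23}$ that lies in $(H_+\otimes H_-)\oplus(H_-\otimes H_+)$. Write it as $\sum_i\xi_i\otimes\eta_i$, where $(\xi_i)$ is an orthonormal basis adapted to the decomposition $H_+\oplus H_-$. By the conjugate equations $(\eta_i)$ is a basis, and $\eta_i\in H_\mp$ when $\xi_i\in H_\pm$. Invariance means that $U_{23}$ and $U_{13}^*$ agree on this vector, that is,
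\[
U(\eta_j\otimes1)=\sum_i\eta_i\otimes u_{ij}^*,
\]
where $u_{ij}$ are the coefficients of $U$ in the basis $(\xi_i)$. So the coefficients of $\pi_-U\pi_+$ are linear combinations of adjoints of coefficients of $\pi_+U\pi_-$. By \eqref{Eq:corner} we get $\pi_-U\pi_+(1\otimes e)=0$. Since $U$ is unitary,
\[
w^*w=\pi_+-(\pi_-U\pi_+)^*(\pi_-U\pi_+),
\]
and therefore $w^*w(1\otimes e)=\pi_+\otimes e$. In other words $ww^*\leqslant w^*w$.

The modular matrix equals $n^{-1}$ on $H_+$, so \eqref{Eq:modular} gives $(\Tr\otimes h)(ww^*)=n^{-2}(\Tr\otimes h)(w^*w)$. We have $w\neq0$, because $(\op{Id}\otimes\varepsilon)(w)=\pi_+$. Hence $ww^*\neq w^*w$. The element $y:=w+(1-w^*w)$ of $M_n(\Pol(\G_n))$ now satisfies
\[
y^*y=1,\qquad yy^*=1-(w^*w-ww^*)\neq1.
\]

For the last assertion, note that the symmetric group $S_{n+1}$ has an irreducible representation of dimension $n$. So $M_n(\Pol(\G_n))$ is a direct summand of the group algebra of $\bGamma_n\times S_{n+1}$, which is a finitely generated amenable quantum group.
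\end{proof}

\begin{rem}
The $C^*$-algebra of $SU_q(2)$ also contains a proper isometry, but it comes from a polar decomposition and does not belong to the Hopf algebra. Here the analogous corner of the fundamental representation is already a partial isometry.
\end{rem}

\subsection{An application: minimal actions on injective factors}
An action of $\G$ on a von Neumann algebra $M$ is \emph{minimal} if every irreducible representation occurs in it and $(M^\G)'\cap M=\C1$. The argument below is a standard one. It needs an amenable dual together with a hyperfinite realization of the representation category, and $\G_n$ has both.

\begin{proof}[Proof of Theorem \ref{Thm:E}]
By \cite{AV16} the category $\cC(\Aut(T),K)$ is unitarily monoidally equivalent to a full subcategory of the finite index bimodules over the hyperfinite $\mathrm{II}_1$ factor $N$. Let $\mathcal K_\beta$ be the bimodule corresponding to an irreducible representation $\beta$ of $\G_n$. Passing to bounded vectors, we get a unitary tensor functor from $\op{Rep}\G_n$ to $C^*$-correspondences over $N$. By \cite{Nes14} every such functor is the spectral functor of an action of $\G_n$ on a $C^*$-algebra with fixed point algebra $N$.

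Let $M$ be the von Neumann algebra generated by this $C^*$-algebra in the GNS representation of the invariant state that extends the trace of $N$. The action extends to $M$, the state is faithful on $M$, and $M^{\G_n}=N$. Every irreducible representation occurs in $M$. As an $N$-bimodule, $L^2(M)$ is the direct sum of $L^2(N)$ and of multiples of the bimodules $\mathcal K_\beta$ with $\beta$ non-trivial. By fullness the latter have no non-zero central vectors. Hence $N'\cap M=\C1$. So $M$ is a factor and the action is minimal.

The crossed product by a minimal action of a compact quantum group is a factor \cite[Section 6]{Vae01}. The corner of $M\rtimes\G_n$ given by the trivial representation is isomorphic to $N$, so $M\rtimes\G_n$ is injective. Finally, $M$ is the fixed point algebra of the dual action of $\bGamma_n$ on $M\rtimes\G_n$. Averaging this action with an invariant mean gives a conditional expectation onto $M$. Hence $M$ is injective.
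\end{proof}

\subsection{Concluding remarks}
Over the complex numbers every semisimple group has a quantized Iwasawa decomposition. Our non-archimedean counterpart falls short of this, since it needs a unipotent radical that is an abelian group of Laurent series. It says nothing about $SL_2(\mathbb Q_p)$ or about simple groups of higher rank. It would be interesting to determine exactly which pairs $(G,K)$ come from amenable quantum groups. Lemma \ref{Lem:norm} gives a first obstruction: all the norms $\|a_E\|$ must be integers.

We also do not know whether the list of mechanisms is now complete. Let $\bGamma$ be any amenable non-unimodular discrete quantum group. Does its dual necessarily have a subquotient that is either a $q$-deformation or a non-Kac quantum group with property $(*)$?

\begin{thebibliography}{BDRV06}

\bibitem[AV16]{AV16} Y.~Arano and S.~Vaes, \emph{$C^*$-tensor categories and subfactors for totally disconnected groups}, in: Operator algebras and applications, Abel Symp. 12, Springer, 2016, 1--43.

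\bibitem[Ban99]{Ban99} T.~Banica, \emph{Representations of compact quantum groups and subfactors}, J. Reine Angew. Math. 509 (1999), 167--198.

\bibitem[BDRV06]{BDRV06} J.~Bichon, A.~De Rijdt and S.~Vaes, \emph{Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups}, Comm. Math. Phys. 262 (2006), 703--728.

\bibitem[Bis94]{Bis94} D.~Bisch, \emph{An example of an irreducible subfactor of the hyperfinite $\mathrm{II}_1$ factor with rational, noninteger index}, J. Reine Angew. Math. 455 (1994), 21--34.

\bibitem[BC25]{BC25} D.~Bisch and J.~C\'aceres, \emph{New hyperfinite subfactors with infinite depth}, preprint, 2025.

\bibitem[Cor19]{Cor19} Y.~Cornulier, \emph{Locally compact wreath products}, J. Aust. Math. Soc. 107 (2019), 26--52.

\bibitem[Cun77]{Cun77} J.~Cuntz, \emph{Simple $C^*$-algebras generated by isometries}, Comm. Math. Phys. 57 (1977), 173--185.

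\bibitem[DC10]{DC10} K.~De Commer, \emph{On cocycle twisting of compact quantum groups}, J. Funct. Anal. 258 (2010), 3362--3375.

\bibitem[FMP17]{FMP17} P.~Fima, K.~Mukherjee and I.~Patri, \emph{On compact bicrossed products}, J. Noncommut. Geom. 11 (2017), 1521--1591.

\bibitem[Izu02]{Izu02} M.~Izumi, \emph{Non-commutative Poisson boundaries and compact quantum group actions}, Adv. Math. 169 (2002), 1--57.

\bibitem[Kap69]{Kap69} I.~Kaplansky, \emph{Fields and rings}, University of Chicago Press, 1969.

\bibitem[Kes59]{Kes59} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354; \emph{Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem[KS24]{KS24} J.~Krajczok and P.~M.~So{\l}tan, \emph{Examples of compact quantum groups with $L^\infty(\mathbb G)$ being a factor}, J. Funct. Anal. 286 (2024).

\bibitem[Nes14]{Nes14} S.~Neshveyev, \emph{Duality theory for nonergodic actions}, M\"unster J. Math. 7 (2014), 413--437.

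\bibitem[NT13]{NT13} S.~Neshveyev and L.~Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, Soci\'et\'e Math\'ematique de France, 2013.

\bibitem[NY16]{NY16} S.~Neshveyev and M.~Yamashita, \emph{Classification of non-Kac compact quantum groups of $SU(n)$ type}, Int. Math. Res. Not. (2016), arXiv:1405.6574.

\bibitem[RV24]{RV24} L.~Rollier and S.~Vaes, \emph{Quantum automorphism groups of connected locally finite graphs and quantizations of discrete groups}, Int. Math. Res. Not. (2024).

\bibitem[Skr06]{Skr06} S.~Skryabin, \emph{New results on the bijectivity of antipode of a Hopf algebra}, J. Algebra 306 (2006), 622--633.

\bibitem[SW90]{SW90} P.~M.~Soardi and W.~Woess, \emph{Amenability, unimodularity, and the spectral radius of random walks on infinite graphs}, Math. Z. 205 (1990), 471--486.

\bibitem[Tom06]{Tom06} R.~Tomatsu, \emph{Amenable discrete quantum groups}, J. Math. Soc. Japan 58 (2006), 949--964.

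\bibitem[Ued99]{Ued99} Y.~Ueda, \emph{A minimal action of the compact quantum group $SU_q(n)$ on a full factor}, J. Math. Soc. Japan 51 (1999), 449--461.

\bibitem[Vae01]{Vae01} S.~Vaes, \emph{The unitary implementation of a locally compact quantum group action}, J. Funct. Anal. 180 (2001), 426--480.

\bibitem[Vae05]{Vae05} S.~Vaes, \emph{Strictly outer actions of groups and quantum groups}, J. Reine Angew. Math. 578 (2005), 147--184.

\bibitem[VDW96]{VDW96} A.~Van Daele and S.~Wang, \emph{Universal quantum groups}, Internat. J. Math. 7 (1996), 255--263.

\bibitem[Wan98]{Wan98} S.~Wang, \emph{Quantum symmetry groups of finite spaces}, Comm. Math. Phys. 195 (1998), 195--211.

\bibitem[Was24]{Was24} M.~Wasilewski, \emph{On quantum Cayley graphs}, Doc. Math. 29 (2024), arXiv:2306.15315.

\bibitem[Wass88]{Wass88} A.~Wassermann, \emph{Ergodic actions of compact groups on operator algebras II. Classification of full multiplicity ergodic actions}, Canad. J. Math. 40 (1988), 1482--1527.

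\bibitem[Wor87]{Wor87} S.~L.~Woronowicz, \emph{Twisted $SU(2)$ group. An example of a non-commutative differential calculus}, Publ. Res. Inst. Math. Sci. 23 (1987), 117--181.

\bibitem[Wor88]{Wor88} S.~L.~Woronowicz, \emph{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. 93 (1988), 35--76.

\end{thebibliography}
\end{document}
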